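\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\def\ZZ{{\mathbb Z}}
\def\DD{{\mathbb D}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\cN{{\mathcal N}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\begin{document}

\title[Clean models on surfaces]{Clean models for sheaves of arbitrary rank on surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a locally constant sheaf of any rank on the complement of a simple normal crossings divisor in a smooth surface of positive characteristic becomes clean, in the sense of Abbes and Saito, after finitely many blowups of points.
\end{abstract}

\maketitle

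\section{Introduction}

A flat meromorphic connection on a complex surface acquires a good formal structure after finitely many blowups of points. This was conjectured by Sabbah and proven by Mochizuki \cite{Mo} and Kedlaya \cite{Ke2}. In characteristic $p>0$, wild ramification takes the place of irregularity, and the corresponding local form is called cleanliness. It says that the ramification of a sheaf along a divisor is controlled by the ramification at the generic points of the divisor. The definition is recalled in Subsection \ref{SubClean}.

Let $X$ be a smooth variety over a perfect field of characteristic $p>0$, let $D$ be a simple normal crossings divisor on $X$ and let $U=X\setminus D$. Let $\Lambda$ be a finite local $\ZZ_\ell$-algebra with $\ell\ne p$, and let $\cF$ be a locally constant constructible sheaf of $\Lambda$-modules on $U$. Kato introduced cleanliness in rank 1 and proved the following.

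\begin{Theorem}\label{Kato}(Kato, \cite[Theorem 4.1]{Ka})
If $X$ is a surface and $\cF$ has rank 1, then $\cF$ becomes clean after finitely many blowups of closed points above $D$.
\end{Theorem}

The definition was extended to isoclinic sheaves by Saito \cite{Sa} and to all sheaves by Abbes and Saito \cite{AS}. It is the hypothesis under which they define the logarithmic characteristic cycle. In \cite[1.14]{AS} they raise the problem of whether every sheaf becomes clean on some proper modification of $(X,D)$ which is an isomorphism over $U$, citing Theorem \ref{Kato} as the known case. Cleanliness asks for a local decomposition into isoclinic sheaves, each of which satisfies a boundedness condition and a nondegeneracy condition. Abbes and Saito obtain boundedness from resolution of singularities \cite[1.8]{AS}. As far as we know, nondegeneracy has remained open in higher rank, even on surfaces.

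We solve the problem for surfaces in Theorem \ref{Main}. It states that \emph{Theorem \ref{Kato} is true with no restriction on the rank}, and that it is enough to keep blowing up the points at which $\cF$ is not clean. Nothing is assumed about $p$ or the monodromy group. We make no claim in dimension three or more.

The method comes from Cutkosky's study of defect Artin-Schreier extensions in \cite{C1} and \cite{C2}, which builds on \cite{CP}. He follows an extension along a valuation through substitutions
$$
x=x_1^m(y_1+\alpha)^{a},\quad y=x_1^q(y_1+\alpha)^{b}.
$$
At each stage the extension has one of two types. The divisibility of the exponents by $p$ decides when the types are exchanged, and the Jacobian ideal obeys an exact recursion. By a formula of Kuhlmann and Piltant \cite[Proposition 3.4]{C2}, the infimum of the values of the Jacobian ideals is zero precisely when the defect is independent in the sense of \cite{Ku}. In \cite{C2} these facts are used to build a tower in which strong local monomialization fails.

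We carry out the same kind of calculation for an arbitrary Galois cover. The two types are replaced by two functions $A$ and $B$, which measure how far the cover stays trivial in the $x$ and $y$ directions. One of them eventually becomes constant, and Lemma \ref{Recursion} follows it through the exchanges. While the other function dominates, its slope is divided by at least $m$ at each step, and so must become zero. The recursion has an error term coming from Frobenius. This is harmless when the normalized conductors have a positive limit, which is the analogue of dependent defect. The analogue of independent defect needs a different argument, given in Proposition \ref{Dichotomy}.

Measuring ramification by radii of convergence is an idea from the theory of $p$-adic differential equations; see \cite{Ke1} and \cite{X}. The use of convexity and integrality of slopes along a path of valuations is modeled on \cite{Ke1} and \cite{Ke2}.

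\section{Preliminaries}

\subsection{Some notation}
Until Section \ref{SecMain}, $X$ is a smooth surface over an algebraically closed field $k$ of characteristic $p>0$. After blowing up a point of $D$, we replace $D$ by its reduced total transform. A closed point of $D$, or its local ring, is \emph{free} if it lies on one component of $D$, and is a \emph{crossing} if it lies on two.

We fix a connected torsor $V\rightarrow U$ under a finite group $G$, with function fields $K\subset L$. If $H$ is a normal subgroup of $G$, a superscript $H$ on an invariant of $V$ denotes the same invariant of $V/H$. A valuation of $K$ is \emph{unibranched} if it has only one extension to $L$.

\subsection{Slopes and clean sheaves}\label{SubClean}
For a prime divisor $E$ over $X$, let $c(E)\ge 0$ be the largest slope of $L/K$ at $E$ for the logarithmic ramification filtration of \cite{AS1}. The \emph{conductor} of $V$ is $\Sigma=\sum_{E\subset D}c(E)E$. Swan conductors are integers by the Hasse-Arf theorem of \cite{X}. Applying this to an irreducible representation of the decomposition group which has slope $c(E)$, we get
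\begin{equation}\label{HA}
|G|\,c(E)\in\ZZ.
\end{equation}

Let $\mathcal I$ be the ideal of the diagonal in the logarithmic self product of $(X,D)$. For an effective rational divisor $\Xi$ supported on $D$, the dilatation $\cP^{\Xi}$ is the relative spectrum of $\sum_{n\ge0}{\rm pr}_2^*\cO_X(\lfloor n\Xi\rfloor)\mathcal I^n$. There is an open immersion $j:U\times U\rightarrow\cP^{\Xi}$, and the diagonal lifts to $\cP^{\Xi}$. Normalize $\cP^{\Xi}$ in ${\rm Isom}({\rm pr}_2^*V,{\rm pr}_1^*V)$. The identity of $V$ lifts the diagonal to this normalization. One says that $V$ is \emph{bounded by} $\Xi+$ at $\xi\in X$ if the normalization is \'etale over $\cP^{\Xi}$ at the lift of $\xi$. A sheaf is bounded by $\Xi+$ if some torsor which trivializes it is. Bounds are preserved by log smooth pullback. We use the following results of \cite{AS}.

\begin{enumerate}
\item[(AS1)] (\cite[1.4]{AS}) $V$ is bounded by $\Xi+$ at the generic point of a component $E$ of $D$ if and only if the coefficient of $E$ in $\Xi$ is at least $c(E)$.
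\item[(AS2)] (\cite[1.5]{AS}) If $G$ has a normal Sylow $p$-subgroup, then $V$ is bounded by $\Sigma+$ everywhere.
\item[(AS3)] (\cite[1.9 and Section 3]{AS}) Suppose that $\Xi$ is integral and $\cF$ is bounded by $\Xi+$. Let $\cH={\mathcal Hom}({\rm pr}_2^*\cF,{\rm pr}_1^*\cF)$. Then $\cP^{\Xi}$ is smooth over $X$ and is a vector bundle over $\Xi$. On each geometric fiber of this bundle, $j_*\cH$ is a finite direct sum of constant sheaves twisted by Artin-Schreier sheaves of linear forms. The forms which occur make up a closed subset of the dual bundle, the \emph{dual support}.
\end{enumerate}

We can now give the definition \cite[1.11]{AS}. A sheaf is \emph{isoclinic} if it has a single slope at each generic point of $D$. These slopes are the coefficients of its conductor $\Xi$. An isoclinic sheaf is \emph{clean} if it is bounded by $\Xi+$ and if, after some faithfully flat log smooth base change $(X',D')\rightarrow(X,D)$ which makes $\Xi$ integral, the dual support misses the zero section. An arbitrary sheaf is \emph{clean at} $\xi$ if, on an \'etale neighborhood of $\xi$, it is a direct sum of clean isoclinic sheaves. The set of such points $\xi$ is open.

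\subsection{Discs}\label{SubDiscs}
The letter $C$ denotes a complete algebraically closed field containing $k$, with a nontrivial real valuation $v$ which is trivial on $k$. We put $|\cdot|=e^{-v}$, and we enlarge $C$ whenever this is convenient. The closed polydisc of \emph{depth} $s$ is defined by $v(T_j)\ge s$ for all $j$, and the open one by $v(T_j)>s$. We use these standard facts.

\begin{enumerate}
\item[(D1)] (Schwarz lemma) A function on the open unit polydisc which is bounded by 1 and vanishes at the origin has value $\ge s$ on the closed polydisc of depth $s$.
\item[(D2)] An invertible function on a polydisc is a constant times $1+f$ with $|f|<1$. Abelian covers of degree prime to $p$ of a closed polydisc are trivial.
\item[(D3)] A torsor on the open unit polydisc which is trivial on the closed polydisc of depth $s>0$ is trivial on one of smaller depth.
\end{enumerate}
For (D3), approximate an idempotent by a function $f$ defined over a larger polydisc. The inequality $|f^2-f|<1$ persists over a slightly larger polydisc, so the idempotent extends.

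\begin{Lemma}\label{Homotopy}
Let $R$ be the local ring of a closed point of $D$, $N$ a closed polydisc and $\DD$ an open disc about $0$. Let $h:N\times\DD\rightarrow U$ be an analytic map along which the elements of $R$ are bounded by 1. If $h^*V$ is trivial on $\{n\}\times\DD$ for every $n\in N$, then $h_\gamma^*V\cong h_0^*V$ for every $\gamma\in\DD$.
\end{Lemma}

\begin{proof}
We may assume that $\DD$ is the open unit disc. Since $V$ is \'etale over $U$, the map $h_0^*V\rightarrow V$ extends uniquely, and so equivariantly, to a lift of $h$ which is formal in $\gamma$. An element $\theta$ of the integral closure of $R$ in $L$ pulls back to a series $\sum\theta_j\gamma^j$, where the $\theta_j$ are functions on $h_0^*V$. At each point of $h_0^*V$, this series is the expansion of $\theta$ along a section over $\DD$. There $\theta$ is bounded by 1, being integral over $R$. Thus $|\theta_j|\le1$ for all $j$, and the formal lift converges on $h_0^*V\times\DD$.
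\end{proof}

\section{Calculations in Galois covers of surfaces}

\subsection{Depths of triviality}
Let $R$ be the local ring of a closed point of $D$ and let $S$ be its integral closure in $L$. Let $x,y$ be regular parameters in $\hat R$ such that $\pi=x$ or $\pi=xy$ is an equation of $D$. A \emph{point} of $R$ is a $k$-algebra homomorphism $Q:\hat R\rightarrow\cO_C$ with $Q(\pi)\ne0$. We write $f(Q)$ for $Q(f)$.

The substitution
\begin{equation}\label{Taylor}
x\mapsto x(1+T_1),\quad y\mapsto y+T_2
\end{equation}
will be used when $R$ is free. Composed with a point $Q$, it maps the open unit bidisc to $U$. We denote this bidisc by $N(Q)$. Let $\Psi(Q)$ be the infimum of the $s>0$ such that $V$ is trivial on the closed bidisc of depth $s$ in $N(Q)$. Define $A(Q)$ and $B(Q)$ in the same way, using the discs $T_2=0$ and $T_1=0$ respectively.

Using $y\mapsto y(1+T_2)$ in (\ref{Taylor}), we define $N^*(Q)$, $\Psi^*(Q)$ and $B^*(Q)$. These also make sense at a crossing. When $R$ is free,
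$$
B^*(Q)=\max\{B(Q)-v(y(Q)),0\}.
$$
A change of parameters induces an automorphism of $\cO_C[[T_1,T_2]]$ which preserves the origin. So $\Psi$ at a free point and $\Psi^*$ at a crossing do not depend on the parameters.

Each substitution extends uniquely to $(S\otimes_R\hat R)[1/\pi]$, giving expansions $\theta\mapsto\sum_I\partial_I\theta\, T^I$. A section of $V$ over a bidisc is given by these expansions, and the elements of $S$ are bounded by 1 on it. Hence
\begin{equation}\label{Hadamard}
\Psi(Q)=\sup\Big(\{0\}\cup\Big\{-\frac{v(\partial_I\theta(Q'))}{|I|}\Big\}\Big).
\end{equation}
Here $I\ne0$, $Q'$ runs through the extensions of $Q$ to $S\otimes_R\hat R$, and $\theta$ runs through any set of generators of the $R$-module $S$. The supremum is finite because $V$ is \'etale over $U$. There are similar formulas for $A$, $B$ and $\Psi^*$.

If $f_n$ is the $n$-th elementary symmetric function of the $G$-conjugates of $\partial_I\theta$, then $\max_{Q'}\{-v(\partial_I\theta(Q'))\}=\max_n\{-v(f_n(Q))/n\}$. Thus each of $\Psi,\Psi^*,A,B$ is a supremum of functions
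\begin{equation}\label{Adm}
Q\mapsto -v(f(Q))/n\quad\mbox{with }0\ne f\in\hat R[1/\pi],\ n\ge1.
\end{equation}
In particular they depend only on $w=v\circ Q$, and we write $\Psi(w)$ and so on. On a closed segment of valuations which are monomial in $x,y$, they are convex and lower semicontinuous, hence continuous.

\begin{Lemma}\label{Product}
Suppose that $R$ is free and $w$ is monomial in $x,y$, with $w(x)>0$ and $w(y)=t\ge0$. Then
$$
\Psi(w)=\max\{A(w),B(w)\}\quad\mbox{and}\quad\Psi^*(w)=\max\{A(w),B(w)-t\}.
$$
\end{Lemma}

\begin{proof}
The inequalities $\ge$ hold at every point. By continuity we may assume that $t>0$. Let $Q$ induce $w$ and let $s>\max\{A(w),B(w)\}$. Every point of the disc $T_2=0$ in $N(Q)$ also induces $w$, so $B$ has the same value at all of them. By Lemma \ref{Homotopy} with $h(T_1,T_2,\gamma)=(T_1,\gamma T_2)$, where $\DD$ has radius slightly larger than 1, $V$ is trivial on the closed bidisc of depth $s$. The same argument applies to $\Psi^*$.
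\end{proof}

\begin{Lemma}\label{Slope}
If $E$ is a component of $D$ through the closed point of $R$, or the exceptional divisor of a monomial valuation in $x,y$ with positive rational weights, then $\Psi^*(\ord_E)=c(E)$.
\end{Lemma}

\begin{proof}
Unimodular monomial substitutions preserve $N^*(Q)$ and its depths. So we may assume that $E$ is the component $x=0$ of $D$, and then that $x,y\in R$. Let $r\ge0$ be rational. Over the generic point of $E$, the completion of $\cP^{rE}$ along the diagonal is given by the normal ring
$$
\mathcal A=\prod_Ix^{-\lfloor r|I|\rfloor}\cO_{X,E}\,T^I.
$$
Its integral closure in $L\otimes_K\mathcal A[1/x]$ is the ring $\mathcal B$ of series $\sum b_IT^I\in L[[T_1,T_2]]$ such that $w'(b_I)\ge-r|I|$ for all extensions $w'$ of $\ord_E$.

Normalization commutes with completion, by excellence. So $V$ is bounded by $rE+$ at the generic point of $E$ if and only if the identity of $V$ extends to an isomorphism of the two pullbacks of $V$ over $\mathcal A[1/x]$. This says that the expansions of the elements of $S$ lie in $L\otimes_K\mathcal A[1/x]$. Since they are integral over $\mathcal A$, it says that they lie in $\mathcal B$. By (\ref{Hadamard}) this means that $r\ge\Psi^*(\ord_E)$. Now apply (AS1).
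\end{proof}

\subsection{A numerical criterion for cleanliness}

\begin{Proposition}\label{Criterion}
Let $\xi\in D$. Suppose that $G$ has a normal Sylow $p$-subgroup with abelian quotient, and that the components of $D$ through $\xi$ are unibranched. If $\xi$ is closed, suppose further that there is a unibranched divisorial valuation $w$ with center $\xi$ such that
\begin{equation}\label{Flat}
\Psi^H(w)=w(\Sigma^H)\quad\mbox{for all normal subgroups $H$ of $G$},
\end{equation}
where $\Psi$ is to be replaced by $\Psi^*$ at a crossing. Then every sheaf $\cF$ which is trivialized by $V$ is clean at $\xi$.
\end{Proposition}

\begin{proof}
Shrink $X$ so that all components of $D$ contain $\xi$, and so that there are \'etale coordinates $x,y$ for which $D$ is $x=0$ or $xy=0$. View $\cF$ as a $\Lambda[G]$-module. Averaging over a normal $p$-subgroup $G'$ is a central idempotent of $\Lambda[G]$. After decomposing $\cF$, we may therefore assume that $\cF^{G'}$ is $0$ or $\cF$ for all such $G'$. The wild ramification groups of a unibranched divisor are normal $p$-subgroups, so $\cF$ is isoclinic.

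Replace $G$ by its image in ${\rm Aut}(\cF)$. Normal $p$-subgroups of the image lift to normal $p$-subgroups of $G$, since the Sylow subgroup is normal. So now $\cF^{G'}=0$ for every nontrivial normal $p$-subgroup $G'$. The conductor of $\cF$ is $\Sigma$, and $\cF$ is bounded by $\Sigma+$ by (AS2).

Define a faithfully flat log smooth map $X'\rightarrow X$ by adjoining $z_1$ and a unit $u_1$ with $x=u_1z_1^{|G|}$ and, at a crossing, $z_2$ and a unit $u_2$ with $y=u_2z_2^{|G|}$. The pullback $\Sigma'$ of $\Sigma$ is integral by (\ref{HA}). The intersection of the dual support with the zero section has constructible image in $X$. It suffices to show that this image contains neither $\xi$ nor a generic point of $D$.

Suppose that it contains one of these points, and let $\xi'\in\Sigma'$ be a point above it at which the zero form occurs. Let $w$ be the given valuation if the point is closed, and $\ord_E$ if it is the generic point of $E$. In the second case (\ref{Flat}) holds by Lemma \ref{Slope}. Let $Q\in X(\cO_C)$ induce $w$, and let $N$ be the closed bidisc of depth $w(\Sigma)>0$ in $N(Q)$, or in $N^*(Q)$ at a crossing. By (\ref{Flat}) and (D3), $V$ is not trivial on $N$.

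Let $G'\ne1$ be the stabilizer of a connected component of $V$ over $N$. It is a $p$-group by (D2). The map $N\rightarrow U$ is defined over the completion of $K$ at $w$. The absolute Galois group of this field commutes with $G$, and it permutes the components transitively because $w$ is unibranched. So all components have the same stabilizer, and $G'$ is normal. Hence $\cF^{G'}=0$, and $\cF$ has no nonzero section on $N$.

We now produce such a section. By choosing the values of the $u_j$, we lift $Q$ to a point $Q'\in X'(\cO_C)$ with center $\xi'$. Let $\varpi$ be the value at $Q'$ of an equation of $\Sigma'$. Define
$$
g:\Spec\cO_C\langle t_1,t_2\rangle\rightarrow\cP^{\Sigma'}
$$
as follows. Its second projection is $Q'$. Its first projection is obtained from $Q'$ by multiplying $u_1$ by $1+\varpi t_1$, and by adding $\varpi t_2$ to $y$ (at a crossing, by multiplying $u_2$ by $1+\varpi t_2$). On the generic fiber, the first projection to $U$ is the map $N\rightarrow U$. The reduced special fiber is mapped linearly into the geometric fiber of the vector bundle at $\xi'$.

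By (AS3), $j_*\cH$ has a section on that fiber which is nonzero at the origin. The ring $\cO_C\langle t_1,t_2\rangle$ is henselian along $\varpi$. So by Gabber's theorem \cite[Tag 09ZI]{St}, the pullback of this section extends to a global section of $g^*j_*\cH$. Since $\cP^{\Sigma'}$ is normal, the stalk of $j_*\cH$ at the origin injects into the stalk of $\cH$ at the generic point of $(Q',Q')$. Thus the section is nonzero on the generic fiber, where it is a homomorphism from a constant sheaf to $\cF|N$. This is a contradiction.
\end{proof}

\subsection{Sequences of quadratic transforms}\label{SubSeq}
For the rest of this section, we fix an infinite sequence of quadratic transforms
\begin{equation}\label{Seq}
R_0\rightarrow R_1\rightarrow R_2\rightarrow\cdots
\end{equation}
of local rings of closed points above $D$. Its union is the ring of a valuation $\nu$ with residue field $k$ \cite[Lemma 12]{Ab}. \emph{We assume that $\nu$ has a unique extension $\omega$ to $L$.} Then $G$ is the inertia group of $\omega$, so it has a normal Sylow $p$-subgroup with abelian quotient. The integral closures $S_i$ of the $R_i$ in $L$ are local, and their union is $\cO_\omega$.

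\begin{Lemma}\label{Unibranch}
For all large $i$ such that $R_i$ is free, the component of $D$ at $R_i$ is unibranched. If every $R_i$ is a crossing, then both components at $R_i$ are unibranched for all large $i$.
\end{Lemma}

\begin{proof}
It suffices in each case to find an extension which is fixed by $G$. Let $O$ be the local ring of the center of $\omega$ on the minimal resolution of $\Spec S_0$. This ring and its quadratic transforms along $\omega$ are $G$-stable.

Suppose that $R_i$ is free and that $S_i$ dominates the first quadratic transform of $O$. Take a $G$-equivariant regular model which dominates the blowup of the closed point of $O$ and the blowup of the closed point of $S_i$. Its fiber over the closed point of $O$ is a tree of curves, containing the first exceptional curve $F_0$. Its fiber $Y$ over the closed point of $S_i$ is a connected subtree which does not contain $F_0$. Both $Y$ and $F_0$ are $G$-stable, and hence so is the first curve $F$ outside $Y$ on the path from $Y$ to $F_0$. Since $F$ meets $Y$ and is not contained in it, $F$ defines a height one prime of $S_i$. This prime lies over $D$, as required.

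Now suppose that every $R_i$ is a crossing, and let $x,y\in R_0$ be parameters with $D=\{xy=0\}$. Then $\nu(x)$ and $\nu(y)$ are rationally independent. Replacing $O$ by a transform along $\omega$, we may assume that $x$ and $y$ are units times monomials in parameters $z_1,z_2$ of $O$. By independence, both $z_j$ divide $xy$ and $\omega(z_1)\ne\omega(z_2)$. So $G$ preserves each ideal $(z_j)$, and it fixes every valuation which is monomial in $z_1,z_2$.

Suppose that $S_i$ dominates $O$, and let $w'$ extend the valuation of a component of $D$ at $R_i$. If $w'$ does not dominate $O$, then it is the valuation of $z_1$ or $z_2$. Suppose that it dominates $O$. Some Laurent monomial in $x,y$ has value zero and transcendental residue, so the same is true of a Laurent monomial in $z_1,z_2$. Hence $w'$ is monomial in $z_1,z_2$.
\end{proof}

\begin{Proposition}\label{Crossing}
If every $R_i$ is a crossing, then the hypotheses of Proposition \ref{Criterion} hold at $R_i$ for all large $i$.
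\end{Proposition}

\begin{proof}
Take $x,y\in R_0$ as above. For $0\le s\le1$, let $w_s$ be the monomial valuation with weights $(1-s,s)$. We first show that $s\mapsto\Psi^*(w_s)$ is Lipschitz.

The field $L$ is finite and separable over $k(x,y)$. Let $\theta$ be one of finitely many generators of $S_0$. Choose $\Theta\in k[x,y,Z]$ with $\Theta(\theta)=0$ and $\Theta_Z(\theta)\ne0$. We use the induction in Eisenstein's theorem. Comparing coefficients of $T^I$ in the expansion of $\Theta(\theta)=0$ shows that $\partial_I\theta$ is a polynomial in $x,y,\theta,\Theta_Z(\theta)^{-1}$ of degree at most $(1+\deg\Theta)(2|I|-1)$. So the coefficients of its characteristic polynomial over $k(x,y)$ are rational functions of degree $O(|I|)$. The Newton slopes of this polynomial for $w_s$ are therefore Lipschitz in $s$, with constant $O(|I|)$. The function $s\mapsto\min_{w'|w_s}w'(\partial_I\theta)$ is continuous and is always equal to one of these slopes, so it satisfies the same bound. The claim now follows from (\ref{Hadamard}).

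Let $E,E'$ be the components of $D$ at $R_i$, and let $E''$ be the exceptional curve of the blowup of $R_i$. Their weights $u,u'$ form a basis of $\ZZ^2$, and $E''$ has weight $u+u'$. Let $n_i$ be the sum of the coordinates of $u+u'$. The three weights determine two adjacent chords of the graph of $\Psi^*(w_s)$. By Lemma \ref{Slope}, the slopes of these chords differ by
$$
n_i\,(c(E)+c(E')-c(E'')).
$$
This is bounded, while $n_i\rightarrow\infty$. By (\ref{HA}), $c(E'')=c(E)+c(E')$ for all large $i$. The same is true for every $V/H$. This is (\ref{Flat}) for $w=\ord_{E''}$, and Lemma \ref{Unibranch} supplies the other hypotheses.
\end{proof}

\subsection{Sequences with infinitely many free points}\label{SubFree}
We now assume that $R_0$ and infinitely many other $R_i$ are free, and we only use indices $i$ for which $R_i$ is free. Let $x_i,y_i$ be parameters in $\hat R_i$ such that $x_i=0$ is the component $E_i$ of $D$. Write $x=x_0$, $y=y_0$, and let $N_i(Q),\Psi_i,A_i,B_i$ be the objects attached to $R_i$. Set
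$$
M_i=\ord_{E_i}(x),\qquad\sigma_i=c(E_i)/M_i.
$$
Each $M_i$ divides the following ones.

Let $\cT_i$ be the set of points $Q$ of $R_i$ which are local homomorphisms and satisfy $v(x(Q))=1$. The $\cT_i$ form a decreasing family of subsets of $\cT_0$. For $Q\in\cT_i$, the bidisc $N_i(Q)$ is the set of $Q'\in\cT_i$ with $|x_i(Q')/x_i(Q)-1|<1$.

Let $w_{i,t}$ be the monomial valuation with $w_{i,t}(x_i)=1/M_i$ and $w_{i,t}(y_i)=t\ge0$. Lemmas \ref{Product} and \ref{Slope} and the description (\ref{Adm}) give
\begin{equation}\label{Bound}
A_i,\,B_i\le\Psi_i\le\sigma_i\ \mbox{ on }\cT_i,\qquad\Psi_i(w_{i,0})=\sigma_i.
\end{equation}
If $j>i$, then $\Psi_j\le\Psi_i$ on $\cT_j$ by (D1). Hence the $\sigma_i$ decrease to a limit $\sigma_\infty\ge0$. This limit plays the part of the distance in \cite{C2}.

\begin{Lemma}\label{Fibers}
There are an irreducible distinguished polynomial $\phi_i\in k[[x]][y]$ and a number $d_i\ge0$ with the following property. A point $Q\in\cT_0$ is in $\cT_i$ if and only if $v(y(Q)-\rho)>d_i$ for some root $\rho$ of $\phi_i(x(Q),y)$.
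\end{Lemma}

\begin{proof}
We may assume that $i>0$. Let $\phi_i$ be the equation of the image of the branch $y_i=0$. On the blowup of $\Spec\hat R_0$ leading to $R_i$, set $g(F)=\ord_F(\phi_i)/\ord_F(x)$ for each component $F$ of $D$. Then $g=0$ on the strict transform of $x=0$. If $F\ne E_i$ is exceptional, then the relations ${\rm div}(\phi_i)\cdot F={\rm div}(x)\cdot F=0$ show that $g(F)$ is a weighted average of the values of $g$ at the neighbors of $F$. So $g$ attains its maximum at $E_i$.

It follows that the only component of ${\rm div}(\phi_i)-g(E_i){\rm div}(x)$ with a positive coefficient is the branch $y_i=0$, and that $E_i$ has coefficient zero. Thus $Q\in\cT_i$ if and only if $v(\phi_i(Q))>g(E_i)$. This condition defines a union of open discs about the roots. They have the same depth because the roots are conjugate.
\end{proof}

Let $C_0$ be the completed algebraic closure of $k((x))$. Among the discs of Lemma \ref{Fibers} over $C_0$, choose a nested sequence $\Delta_i$. For $Q\in\cT_i$, the \emph{vertical disc} through $Q$ is defined by $x=x(Q)$ and $v(y-y(Q))>d_i$. It is the base change of $\Delta_i$ along an isometric $k$-embedding $\iota:C_0\rightarrow C$ with $\iota(x)=x(Q)$. It lies in $N_i(Q)$, by (D2) applied to $x_i$.

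\begin{Proposition}\label{Dichotomy}
Suppose that either all $M_i$ are prime to $p$, or the power of $p$ dividing $M_i$ is unbounded. Then at least one of the following holds.
\begin{enumerate}
\item[a)] $\Psi_i=\sigma_i$ on $\cT_i$ for all large $i$.
\item[b)] No formal branch passes through all points of (\ref{Seq}), the function $B_0$ is constant on $\cT_i$ for large $i$, and either $\sigma_\infty>0$ or all $M_i$ are prime to $p$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We begin with a sufficient condition for $\Psi_i$ to be constant. Suppose that for all $Q,Q'\in\Delta_i(C)$ there are an open disc $\DD$ about $0$ and an analytic map
\begin{equation}\label{Move}
h:N_i(Q)\times\DD\rightarrow N_i(Q)
\end{equation}
such that $h_0$ is the identity, $h_\gamma(Q)=Q'$ for some $\gamma$, and $h^*V$ is trivial on each $\{Q''\}\times\DD$. By (D1), $h_\gamma$ maps the closed bidisc of depth $s$ about $Q$ into the one about $Q'$. Lemma \ref{Homotopy} then gives $\Psi_i(Q)\le\Psi_i(Q')$. So $\Psi_i$ is constant on $\Delta_i$, and therefore on $\cT_i$. The constant is $\sigma_i$, by continuity along $w_{i,t}$.

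If $V$ is trivial on some $\Delta_i$, then $h=(x,y+\gamma)$ with $v(\gamma)>d_i$ is such a map, for this and all larger $i$. So a) holds. From now on we assume that $V$ is nontrivial on every $\Delta_i$.

The $\Delta_i$ then have no common $C_0$-point. Indeed, suppose that they have one. If $d_i\rightarrow\infty$, then $V$ is trivial on $\Delta_i$ for large $i$. If $d_i$ is bounded, then the intersection contains a disc, and so infinitely many points algebraic over $k((x))$. These give distinct branches through all points of (\ref{Seq}), which is impossible. It also follows that no branch passes through all points of (\ref{Seq}), since one of its finitely many roots would lie in every $\Delta_i$.

Thus the $\Delta_i$ form a basis of neighborhoods of a Berkovich point of type 4. A point of type 4 on a smooth curve has a basis of neighborhoods which are open discs \cite[Section 3.6]{Be}. Choose a point of the cover above our point, and let $\Delta_i'$ be the component above $\Delta_i$ which contains it. For $i\ge l$, with $l$ large, the $\Delta_i'$ are open discs in a common coordinate $\eta$, and they have the same stabilizer $J\ne1$ in $G$. For $\eta_0\in\Delta_l'(C)$ we have
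\begin{equation}\label{Factor}
y(\eta)-y(\eta_0)=u_{\eta_0}(\eta)\prod_{g\in J}(\eta-g\eta_0),
\end{equation}
with $u_{\eta_0}$ invertible on $\Delta_l'$. Since the cover is \'etale, $dy/d\eta$ and the functions $g\eta-\eta$ for $g\ne1$ are invertible, so they have constant absolute values. Rescale $\eta$ so that $\min_{g\ne1}|g\eta-\eta|=1$, and put $\delta=v(dy/d\eta)$. This is a rational number.

By (\ref{Factor}), the open unit disc about $\eta_0$ maps isomorphically onto the open disc of depth $\delta$ about $y(\eta_0)$. The closed unit disc maps into the closed disc of depth $\delta$, and it contains two points of one fiber. Therefore $\delta>d_i$ for all $i$, and $B_0=\delta$ on $\cT_l$. Applying (D1) to the inclusion of a vertical disc in $N_i(Q)$, we also get
$$
\sigma_i\ge\delta-d_i>0.
$$
So b) holds unless $\sigma_\infty=0$ and the power of $p$ dividing $M_i$ is unbounded. We assume that this is the case, and we prove a) by constructing maps (\ref{Move}).

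We have $d_i\rightarrow\delta$. By the Cauchy inequality, the radius of $\Delta_i'$ is at most $e^{\delta-d_i}$. So these radii decrease to 1, and $|g\eta-\eta|=1$ for all $g\ne1$ in $J$. By (D2), the residue of $g\eta-\eta$ is a constant $\lambda_g\in k$. The map $g\mapsto\lambda_g$ is an injective homomorphism, so
$$
P(\gamma)=\prod_{g\in J}(\gamma-\lambda_g)
$$
is an additive polynomial over $k$.

Fix a disc $\Delta'_{l'}$ which is strictly smaller than $\Delta_l'$. By (D1) and (D2), all invertible functions on $\Delta_l'$ are constant on $\Delta'_{l'}$ up to a relative error which is uniformly less than 1. We apply this to $g\eta-\eta$, to $dy/d\eta$ and to $u_{\eta_0}$, noting that $u_{\eta_0}(\eta_0)\prod_{g\ne1}(\eta_0-g\eta_0)=(dy/d\eta)(\eta_0)$. From (\ref{Factor}) we obtain $a\in C_0$ with $v(a)=\delta$ and $\varepsilon>0$ such that
\begin{equation}\label{Approx}
v\big(y(\eta_0+\gamma)-y(\eta_0)-aP(\gamma)\big)\ge\delta+\varepsilon
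\end{equation}
whenever $\eta_0\in\Delta'_{l'}(C)$ and $v(\gamma)\ge-\varepsilon$.

The constant $a$ belongs to a single vertical disc. We replace it by a function on the whole bidisc. Choose $j$ such that the denominator $n$ of $\delta M_j$ is prime to $p$. By (D1) and (D2) applied to $x_j$ on $\Delta_j$, there is $\beta\in k^\times$ such that, after decreasing $\varepsilon$,
$$
v(\beta x_j^{n\delta M_j}/a^n-1)\ge\varepsilon\quad\mbox{on $\Delta_i$ for all large $i$}.
$$
Given $Q,Q'\in\Delta_i(C)$, let $b$ be an analytic $n$-th root of $\beta x_j^{n\delta M_j}$ on $N_i(Q)$. Let $Q''\in N_i(Q)$, and identify the vertical disc through $Q''$ with $\Delta_i$ by an embedding $\iota$. Then
\begin{equation}\label{Root}
v\big(b(Q'')-\zeta\,\iota(a)\big)\ge\delta+\varepsilon
\end{equation}
for some $n$-th root of unity $\zeta$, which depends on $Q''$.

Since $k$ is perfect, finitely many nonzero additive polynomials have a nonzero common right multiple under composition. So there are nonzero additive polynomials $\tilde P$ and $P_\zeta$ over $k$ with $\zeta\tilde P=P\circ P_\zeta$ for all $n$-th roots of unity $\zeta$. Define
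$$
h=(x,\,y+b\,\tilde P(\gamma)),\qquad\DD=\{\gamma\mid v(\tilde P(\gamma))>d_i-\delta\}.
$$
The set $\DD$ is the open disc of depth $(d_i-\delta)/\deg\tilde P$, which tends to $0$. The map $h$ preserves vertical discs, so it maps into $N_i(Q)$. Further, $h_0$ is the identity and $h_\gamma(Q)=Q'$ for some $\gamma\in\DD$.

Let $\eta_0$ lie above $Q''$. By (\ref{Approx}) and (\ref{Root}), for all large $i$ and independently of $Q''$, the maps
$$
\gamma\mapsto y(Q'')+b(Q'')\tilde P(\gamma)\quad\mbox{and}\quad\gamma\mapsto y(\eta_0+P_\zeta(\gamma))
$$
from $\DD$ to the vertical disc differ by a function of value at least $\delta+\varepsilon/2$. The second map lifts to $V$. Since $V$ is trivial on every open disc of depth $\delta$ in the vertical disc, Lemma \ref{Homotopy} applies to the linear interpolation between the two maps, over each closed subdisc of $\DD$. So the first map lifts to $V$ as well. Thus $h$ is a map (\ref{Move}), and a) holds.
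\end{proof}

\subsection{The recursion}\label{SubRec}
We keep the notation of Subsection \ref{SubFree}. Omitting an initial part of (\ref{Seq}) divides the $M_i$ by a constant and multiplies the $\sigma_i$ by it. So we may assume that the hypothesis of Proposition \ref{Dichotomy} holds, and that $\sigma_0^H<p\,\sigma_\infty^H$ for every $H$ with $\sigma_\infty^H>0$.

Let $\cN$ be the set of normal subgroups $H$ such that a) fails for $V/H$. In this subsection we assume that $\cN\ne\emptyset$. For $H\in\cN$, put $\kappa^H=0$ if all $M_i$ are prime to $p$, and $\kappa^H=\sigma_0^H/p$ otherwise. Since b) holds for $V/H$, and since $\sigma_i^H=0$ would imply a), we have
\begin{equation}\label{Kappa}
\sigma_i^H>\kappa^H\quad\mbox{for all $i$ and all }H\in\cN.
\end{equation}

We now choose a subsequence of the free rings, together with parameters, and renumber it by $0,1,2,\ldots$. Suppose that $x_i,y_i$ have been chosen. The sequence (\ref{Seq}) does not follow the branch $y_i=0$ forever, and it does not end in crossings. So it eventually leaves the singular points of the total transform of $x_iy_i=0$. It does so at a free point $R_{i+1}$ on the divisor of a monomial valuation with coprime positive weights $(m,q)=(m_i,q_i)$. After extracting roots of units, we can choose parameters in $\hat R_{i+1}$ and $0\ne\alpha\in k$ so that
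\begin{equation}\label{SubI}
x_i=x_{i+1}^m,\quad y_i=x_{i+1}^q(y_{i+1}+\alpha)
\end{equation}
if $p\nmid m$. If $p\nmid q$, we can choose them so that
\begin{equation}\label{SubII}
x_i=x_{i+1}^m(y_{i+1}+\alpha),\quad y_i=x_{i+1}^q.
\end{equation}
To decide between these, we give each index a type, $A$ or $B$. The index $0$ has type $B$, and we continue according to this table.
$$
\begin{array}{c|c|c|c}
\mbox{type of }i&\mbox{condition}&\mbox{substitution}&\mbox{type of }i+1\\ \hline
B&p\nmid m&(\ref{SubI})&B\\
A&p\nmid q&(\ref{SubII})&B\\
B&p\mid m&(\ref{SubII})&A\\
A&p\mid q&(\ref{SubI})&A
\end{array}
$$
We have $M_{i+1}=m_iM_i$. Further, $m_i>1$ infinitely often, since otherwise the points of (\ref{Seq}) would eventually lie on a smooth formal branch. Let $t_i=q_i/M_{i+1}$. Then $v(y_i)=t_i$ on $\cT_{i+1}$, and $w_{i+1,0}$ restricts to $w_{i,t_i}$. Set
$$
(W_i,Z_i,e_i,e_i')=\left\{\begin{array}{ll}
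(B_i,A_i,t_i,0)&\mbox{if $i$ has type $B$},\\
(A_i,B_i,0,t_i)&\mbox{if $i$ has type $A$}.
\end{array}\right.
$$
The parameters, the types and the numbers $e_i,e_i'$ do not depend on $H$. For a function with index $i$, we abbreviate $Z_i(w_{i,t})$ to $Z_i(t)$.

\begin{Lemma}\label{Recursion}
The following hold for $V/H$, for every $H\in\cN$.
\begin{enumerate}
\item[1)] $\max\{W_{i+1},\kappa\}=\max\{W_i-e_i,\kappa\}$ on $\cT_{i+1}$.
\item[2)] $\Psi_{i+1}\ge Z_i-e_i'$ on $\cT_{i+1}$.
\item[3)] $\sigma_{i+1}=\max\{W_i(t_i)-e_i,\,Z_i(t_i)-e_i'\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The substitutions are monomial in $x_{i+1}$ and $y_{i+1}+\alpha$, with determinant prime to $p$. So for $Q\in\cT_{i+1}$ they identify $N_{i+1}(Q)$ with $N_i^*(Q)$, preserving depths. This gives 2). Statement 3) follows from Lemmas \ref{Product} and \ref{Slope}.

We prove 1). In the first row of the table, moving $y_{i+1}$ fixes $x_i$, and $B_{i+1}=B_i^*$. In the second row it fixes $y_i$, and $B_{i+1}=A_i$.

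The last two rows do not occur if all $M_i$ are prime to $p$, so there $\kappa=\sigma_0/p$. In both rows $A_{i+1}$ is computed on the disc
$$
T\mapsto(x_i(1+T)^m,\ y_i(1+T)^q).
$$
Suppose that $p\mid m$, and restrict to $v(T)\ge s$ with $s>\kappa$. Then
$$
v((1+T)^m-1)\ge ps>\sigma_0\ge\sigma_i.
$$
Consider the map $(T,\gamma)\mapsto(x_i(1+\gamma((1+T)^m-1)),\,y_i(1+T)^q)$, with $\gamma$ in an open disc of radius slightly larger than 1. By (\ref{Bound}), $V$ is trivial on the $\gamma$-disc for each $T$. By Lemma \ref{Homotopy}, $V$ is trivial on our disc if and only if it is trivial on $T\mapsto(x_i,y_i(1+T)^q)$. Since $p\nmid q$, we get $\max\{A_{i+1},\kappa\}=\max\{B_i^*,\kappa\}$. If $p\mid q$, the same argument removes the factor $(1+T)^q$, and gives $\max\{A_{i+1},\kappa\}=\max\{A_i,\kappa\}$.
\end{proof}

\begin{Lemma}\label{Decay}
Let $\Phi$ be a finite valued supremum of functions, each of which is a constant plus a function (\ref{Adm}) for $R_i$. Let $r$ and $r'$ be the negatives of the right derivatives at $t=0$ of $\Phi(w_{i,t})$ and $\Phi(w_{i+1,t})$. Then $r'$ is finite and $0\le r'\le r/m_i$.
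\end{Lemma}

\begin{proof}
Both functions of $t$ are convex and nonincreasing. Let $0\ne f\in\hat R_i[1/x_i]$. Its initial form for $w_{i,t_i}$ is a monomial $x_i^ay_i^b$, with $b\ge0$, times a polynomial of some degree $d$ in $y_i^m/x_i^q$. Looking at the term of highest degree in $y_i$, we get $w_{i,t_i}(f)\ge w_{i,0}(f)+mdt_i$. Now $y_i^m/x_i^q$ is a power of $y_{i+1}+\alpha$ with exponent prime to $p$. So the polynomial vanishes to order at most $d$ at $y_{i+1}=0$, and $w_{i+1,t}(f)\le w_{i,t_i}(f)+dt$. With $\lambda=t/(mt_i)$, these inequalities give
$$
-w_{i+1,t}(f)-\lambda w_{i,0}(f)\ge-(1+\lambda)w_{i,t_i}(f).
$$
Taking suprema, we get $\Phi(w_{i+1,t})+\lambda\Phi(w_{i,0})\ge(1+\lambda)\Phi(w_{i,t_i})$. Hence
$$
r'\le\frac{\Phi(w_{i,0})-\Phi(w_{i,t_i})}{mt_i}\le\frac rm.\qedhere
$$
\end{proof}

By b) and Lemma \ref{Recursion}, there is an $l$ such that for $i\ge l$ and $H\in\cN$, the function $\max\{W_i^H,\kappa^H\}$ is a constant $\tau_i^H$ on $\cT_i$. We have
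\begin{equation}\label{Tau}
\tau_{i+1}^H=\max\{\tau_i^H-e_i,\kappa^H\},\qquad\tau_i^H\le\sigma_i^H.
\end{equation}
We say that $i\ge l$ is \emph{tight} for $H$ if $\tau_i^H=\sigma_i^H$. In that case $\Psi_i^H=\sigma_i^H$ on $\cT_i$, by (\ref{Bound}) and (\ref{Kappa}).

Suppose that $i$ is not tight for $H$, and omit $H$ from the notation. By Lemma \ref{Product} and continuity, $\Psi_i(t)=Z_i(t)$ for small $t\ge0$, and $\Psi_i^*(t)$ is $Z_i(t)$ or $Z_i(t)-t$ according to the type of $i$. For $t=1/(nM_i)$, Lemma \ref{Slope} gives
$$
\frac{\Psi_i^*(t)-\Psi_i^*(0)}{t}=c(F_n)-n\,c(E_i),
$$
where $F_n$ is the divisor with weights $(n,1)$. By (\ref{HA}),
\begin{equation}\label{Integral}
\mbox{the right derivative of $Z_i(t)$ at $0$ is in }\tfrac1{|G|}\ZZ\cup\{-\infty\}.
\end{equation}

We need (\ref{Flat}) for all quotients of $G$ at the same index. In particular we must exclude that two quotients take turns in failing it, in the way that the two extensions of \cite{C2} alternate between their types. For this reason the next lemma treats several quotients together.

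\begin{Lemma}\label{Persist}
Let $\cN'$ be a nonempty subset of $\cN$, and let $a_H$ be real numbers for $H\in\cN'$. Suppose that for all large $i$,
\begin{equation}\label{Gap}
\max_{H\in\cN'}(\tau_i^H-a_H)<\max_{H\in\cN'}(\sigma_i^H-a_H).
\end{equation}
Then there is an $H\in\cN'$ such that, for all large $i$, the index $i$ is not tight for $H$ and $Z_i^H(t)=\sigma_i^H$ for all $t\ge0$.
\end{Lemma}

\begin{proof}
Let $i$ be large, and let $\cN_i$ be the set of $H$ at which the maximum on the right of (\ref{Gap}) is attained. The index $i$ is not tight for any $H\in\cN_i$. Put $\Phi_i=\max_{H\in\cN'}(Z_i^H-a_H)$. For small $t\ge0$,
\begin{equation}\label{Max}
\Phi_i(t)=\max_{H\in\cN_i}(Z_i^H(t)-a_H)=\max_{H\in\cN'}(\Psi_i^H(t)-a_H).
\end{equation}
Let $-r_i$ be the right derivative of $\Phi_i(t)$ at $0$.

By 3) of Lemma \ref{Recursion}, $\sigma_{i+1}^H\ge Z_i^H(t_i)-e_i'$ for all $H$. Equality holds for $H\in\cN_{i+1}$, because then $W_i^H(t_i)-e_i\le\tau_{i+1}^H<\sigma_{i+1}^H$. Together with 2) of that lemma and (\ref{Max}), this shows that
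$$
\Phi_{i+1}(w_{i+1,t})\ge\Phi_i(w_{i+1,t})-e_i'
$$
for small $t$, with equality at $t=0$. By Lemma \ref{Decay}, $r_{i+1}$ is finite and $r_{i+1}\le r_i/m_i$. Since $m_i>1$ infinitely often, $r_i\rightarrow0$. By (\ref{Integral}) and (\ref{Max}), $r_i=0$ for large $i$.

For such an $i$, there is an $H\in\cN_i$ for which $Z_i^H(t)$ has derivative zero at $0$. This function is convex and nonincreasing, so it is constant. Then
$$
\sigma_{i+1}^H-a_H\ge Z_i^H(t_i)-e_i'-a_H=\Phi_i(t_i)-e_i'=\Phi_{i+1}(0),
$$
so $H\in\cN_{i+1}$. The argument of the last paragraph, applied to the single function $Z_i^H$, now shows that $Z_{i+1}^H(t)$ is constant. The lemma follows by induction.
\end{proof}

\section{The existence of clean models on surfaces}\label{SecMain}

\begin{Theorem}\label{Main}
Let $X$ be a smooth surface over a perfect field of characteristic $p>0$, let $D$ be a simple normal crossings divisor on $X$, and let $\cF$ be a locally constant constructible sheaf of $\Lambda$-modules on $U=X\setminus D$. Put $X_0=X$, and let $X_{n+1}$ be the blowup of $X_n$ at the points where $\cF$ is not clean. Then there are finitely many such points on each $X_n$, and there are none when $n$ is large.

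In particular, there is a projective morphism $X'\rightarrow X$ from a smooth surface, which is an isomorphism over $U$, such that $X'\setminus U$ is a simple normal crossings divisor along which $\cF$ is clean.
\end{Theorem}

\begin{proof}
Cleanliness and blowups of reduced finite sets commute with algebraic extensions of the perfect ground field. So we may assume that this field is algebraically closed, and that $X$ is connected. Let $V$ be a connected $G$-torsor which trivializes $\cF$.

On an \'etale neighborhood of a generic point of $D$, we can replace $G$ by the inertia group. So $\cF$ is clean at this point, by Proposition \ref{Criterion}. Since the clean locus is open, its complement is finite. The same holds on each $X_n$.

Suppose that the process does not stop. By K\"onig's lemma, there is an infinite sequence of quadratic transforms (\ref{Seq}) such that $\cF$ is not clean at any $R_i$. Choose an extension $\omega$ to $L$ of its valuation $\nu$. For large $i$, the distinct extensions of $\nu$ have distinct centers on the integral closure of $R_i$. The decomposition field of $\omega$ then defines an \'etale neighborhood of the closed point of $R_i$. Cleanliness is \'etale local, so we may pass to this neighborhood and assume that $\omega$ is the only extension of $\nu$. We are now in the situation of Subsection \ref{SubSeq}.

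By Propositions \ref{Crossing} and \ref{Criterion}, infinitely many $R_i$ are free. We normalize the sequence as at the start of Subsection \ref{SubRec}, and we pass to the subsequence constructed there if $\cN\ne\emptyset$, and to the subsequence of all free rings otherwise. By Lemma \ref{Unibranch}, $E_i$ and $E_{i+1}$ are unibranched for large $i$. The valuation $w_{i+1,0}$ dominates $R_i$, and its value on the conductor of $V/H$ at $R_i$ is $\sigma_i^H$. So Proposition \ref{Criterion} will give a contradiction once we find arbitrarily large $i$ such that
\begin{equation}\label{Goal}
\Psi_i^H(w_{i+1,0})=\sigma_i^H
\end{equation}
for all normal subgroups $H$ of $G$.

If $H\notin\cN$, then (\ref{Goal}) holds for all large $i$, by the definition of $\cN$.

Suppose that $H\in\cN$ has only finitely many tight indices. Lemma \ref{Persist} applies to $\cN'=\{H\}$, and gives $Z_i^H(t_i)=\sigma_i^H$ for all large $i$. By (\ref{Bound}), equation (\ref{Goal}) again holds for all large $i$.

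Finally, let $\cN'$ be the set of $H\in\cN$ which have infinitely many tight indices, and suppose that it is not empty. For $H\in\cN'$ the sequence $\tau_i^H$ is nonincreasing, and by (\ref{Kappa}) it exceeds $\kappa^H$ infinitely often. So it always exceeds $\kappa^H$. Put $a_H=\tau_l^H$. By (\ref{Tau}),
$$
\tau_i^H-a_H=-(e_l+\cdots+e_{i-1}),
$$
which does not depend on $H\in\cN'$. The conclusion of Lemma \ref{Persist} is false for $\cN'$, so (\ref{Gap}) fails for infinitely many $i$. For each such $i$ we have $\sigma_i^H-a_H\le\tau_i^H-a_H$ for all $H\in\cN'$. Thus $i$ is tight for all $H\in\cN'$ at once, and (\ref{Goal}) holds for all of them.

Hence (\ref{Goal}) holds for every $H$ at infinitely many $i$. So $\cF$ is clean at some $R_i$, which is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS1} A. Abbes and T. Saito, Ramification of local fields with imperfect residue fields, Amer. J. Math. 124 (2002), 879--920.

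\bibitem{AS} A. Abbes and T. Saito, Ramification and cleanliness, Tohoku Math. J. 63 (2011), 775--853; arXiv:1007.3873.

\bibitem{Ab} S. Abhyankar, On the valuations centered in a local domain, Amer. J. Math. 78 (1956), 321--348.

\bibitem{Be} V. Berkovich, \'Etale cohomology for non-Archimedean analytic spaces, Publ. Math. IH\'ES 78 (1993), 5--161.

\bibitem{C1} S.D. Cutkosky, Erratic birational behavior of mappings in positive characteristic, arXiv:2111.12818.

\bibitem{C2} S.D. Cutkosky, A counterexample to strong local monomialization in a tower of two independent defect Artin-Schreier extensions, Ann. Fac. Sci. Toulouse Math. 33 (2024), 915--935.

\bibitem{CP} S.D. Cutkosky and O. Piltant, Ramification of valuations, Adv. Math. 183 (2004), 1--79.

\bibitem{Ka} K. Kato, Class field theory, $\mathcal D$-modules, and ramification on higher dimensional schemes, Part I, Amer. J. Math. 116 (1994), 757--784.

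\bibitem{Ke1} K. Kedlaya, Swan conductors for $p$-adic differential modules, I, Algebra Number Theory 1 (2007), 269--300; II, J. Inst. Math. Jussieu 10 (2011), 191--224.

\bibitem{Ke2} K. Kedlaya, Good formal structures for flat meromorphic connections, I: Surfaces, Duke Math. J. 154 (2010), 343--418.

\bibitem{Ku} F.-V. Kuhlmann, A classification of Artin-Schreier defect extensions and characterizations of defectless fields, Illinois J. Math. 54 (2010), 397--448.

\bibitem{Mo} T. Mochizuki, Good formal structure for meromorphic flat connections on smooth projective surfaces, Adv. Stud. Pure Math. 54 (2009), 223--253.

\bibitem{Sa} T. Saito, Wild ramification and the characteristic cycle of an $\ell$-adic sheaf, J. Inst. Math. Jussieu 8 (2009), 769--829.

\bibitem{St} The Stacks Project, https://stacks.math.columbia.edu.

\bibitem{X} L. Xiao, On ramification filtrations and $p$-adic differential modules, I: the equal characteristic case, Algebra Number Theory 4 (2010), 969--1027; arXiv:0801.4962.

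\end{thebibliography}

\end{document}
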